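\documentclass[reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[british]{babel}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\otp}{\operatorname{otp}}
\newcommand{\U}{\mathcal U}

\title[Countable ordinals and cliques of size five]{Countable partition ordinals and\\ cliques of size five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The relation $\alpha\to(\alpha,m)^2$ asserts that every graph on the ordinal~$\alpha$ has an independent set of order type~$\alpha$ or a clique of size~$m$. It is an old problem, going back to Erd\H{o}s and Hajnal, to determine the countable ordinals with this property. We solve the problem for $m=5$: the infinite solutions are $\omega$, $\omega^2$ and the ordinals of the form $\omega^{\omega^{\omega^\beta}}$. The new part is the positive relation for the last family, which strengthens a theorem of Schipperus from triangles to cliques of size five.
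\end{abstract}

\maketitle

\section{Introduction}

Given an ordinal~$\alpha$ and an integer $m\geq 3$, one writes
\begin{equation*}
\alpha\to(\alpha,m)^2
\end{equation*}
if every graph with vertex set~$\alpha$ contains an independent set of order type~$\alpha$ or a clique with $m$ vertices. For $\alpha=\omega$ this follows from Ramsey's theorem. P.~Erd\H{o}s and A.~Hajnal asked which countable ordinals satisfy the relation for $m=3$, and whether the answer changes with~$m$ (see~\cite{erdos-hajnal} and the survey~\cite{hajnal-larson}).

The first examples did not depend on~$m$. E.~Specker~\cite{specker} proved $\omega^2\to(\omega^2,m)^2$ for all~$m$. The same holds for~$\omega^\omega$, by work of C.~C.~Chang~\cite{chang} for $m=3$ and of E.~C.~Milner in general (see J.~Larson's proof in~\cite{larson-short}). F.~Galvin and Larson~\cite{galvin-larson} showed that any countable $\alpha>\omega^2$ with $\alpha\to(\alpha,3)^2$ has the form $\omega^{\omega^\gamma}$ with $\gamma>0$. For these ordinals, the known results depend on the length~$k$ of the Cantor normal form $\gamma=\omega^{\beta_1}+\dots+\omega^{\beta_k}$. R.~Schipperus~\cite{schipperus} established $\alpha\to(\alpha,3)^2$ for $k\leq 2$. On the negative side, work of C.~Darby~\cite{darby}, Schipperus~\cite{schipperus} and Larson~\cite{larson-pentagrams} yields
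\begin{equation}\label{eq:negative}
\begin{aligned}
\alpha&\not\to(\alpha,5)^2&&\text{for }k=2,\\
\alpha&\not\to(\alpha,4)^2&&\text{for }k=3,\\
\alpha&\not\to(\alpha,3)^2&&\text{for }k\geq4
\end{aligned}
\end{equation}
(see~\cite[Section~9]{hajnal-larson} for the collected results). For $\gamma=\omega^\beta$ with $\beta$ a successor, Darby~\cite{darby} has shown that the relation fails once $m$ exceeds a certain large Ramsey number. This leaves a wide gap in the case $k=1$, which begins with the ordinal~$\omega^{\omega^\omega}$ and $m=4$. To the best of our knowledge, the literature contains no value $m\geq 3$ for which all countable solutions have been determined. We determine them for $m=5$:

\begin{theorem}\label{thm:main}
For an infinite countable ordinal~$\alpha$, the following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item we have $\alpha\to(\alpha,5)^2$,
\item we have $\alpha=\omega$ or $\alpha=\omega^2$ or $\alpha=\omega^{\omega^{\omega^\beta}}$ for some countable ordinal~$\beta$.
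\end{enumerate}
\end{theorem}

The implication from~(i) to~(ii) is a combination of the results just quoted. Our contribution is the converse, for $\beta>0$. In particular we obtain $\omega^{\omega^\omega}\to(\omega^{\omega^\omega},m)^2$ for $m=4$ and $m=5$. We do not settle the classification for $m=3$, where the case $k=3$ is the remaining obstacle (cf.~\cite{three-cursor}), nor the one for~$m=4$.

The framework of our proof is due to Larson~\cite{larson-short} and Schipperus~\cite{schipperus}. Elements of~$\alpha$ are represented by finite trees, and two trees are written down in alternating phases. The places where a tree is interrupted, which we call cuts, are announced in advance by marks at its nodes. One obtains a dichotomy: either there is an independent set of type~$\alpha$, or there is a strategy that produces edges. Schipperus constructs a triangle by running three plays of such a strategy at once, so that certain cuts are shared between the plays. In the indecomposable case he also records the levels at which the paths to the cuts separate. Sections~\ref{sect:trees} and~\ref{sect:independent} contain a self-contained version of this framework.

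For a clique of size five we must run ten plays, four on each tree. This is done in Section~\ref{sect:cliques}, by means of two observations. First, our marks describe the levels of separation hereditarily, along the fundamental sequences below~$\beta$. As a consequence, \emph{any} two cuts of one play can be identified with \emph{any} two cuts of another. This suffices unless the strategy writes one tree entirely during the construction of the other. In that case we need to control a third cut, in just one place. Here we use the second observation: two plays that begin in the same way reach their first node with several marks at the same time, and at this node one of them can be compressed into a gap of the other.

\section{Marked trees and transcripts}\label{sect:trees}

In this section we represent ordinals by finite trees and define what it means that edges can be produced by a strategy. We fix a countable ordinal~$\beta$ and put $\alpha:=\omega^{\omega^{\omega^\beta}}$. By a number we always mean a positive integer.

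For each ordinal $0<\eta\leq\beta$, choose ordinals $\eta[1]\leq\eta[2]\leq\dots<\eta$ such that $\sup_i(\eta[i]+1)=\eta$. We then have
\begin{equation}\label{eq:ladder}
\omega^{\eta[1]}+\omega^{\eta[2]}+\dots=\omega^\eta.
\end{equation}
A \emph{stack} is a finite sequence of ordinals $\leq\beta$. We write $(\eta,\tau)$ for the stack with top entry~$\eta$ and remainder~$\tau$. Its norm is given by $\|\emptyset\|:=0$ and $\|(\eta,\tau)\|:=\|\tau\|+\omega^\eta$.

\begin{definition}
By recursion on~$\|\sigma\|$ we define a set $T(\sigma)$ of finite ordered trees, in which each node carries a stack and a number. The root of a tree in $T(\sigma)$ has stack~$\sigma$ and an arbitrary number~$n$.
\begin{enumerate}[label=(\alph*)]
\item If $\sigma$ is empty, the root is a \emph{leaf}.
\item If $\sigma=(0,\tau)$, the root is a \emph{branching node}. It has $n$ immediate subtrees from~$T(\tau)$, which are numbered $1,\dots,n$ from left to right.
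\item If $\sigma=(\eta,\tau)$ with $\eta>0$, the root is an \emph{expanding node}. It has one immediate subtree, which lies in $T(\eta[n],\dots,\eta[1],\tau)$.
\end{enumerate}
We write $T$ for $T(\sigma)$ when $\sigma$ has the single entry~$\beta$.
\end{definition}

The nodes of a tree are always listed in preorder: first the root, and then the immediate subtrees from left to right. The resulting sequence of numbers determines the tree and is called its \emph{code}. By induction on~$\|\sigma\|$, each infinite sequence of numbers has exactly one initial segment that is the code of a tree in~$T(\sigma)$. Hence a tree that is built node by node will be complete after finitely many steps, whichever numbers we choose. We order trees by the lexicographic order of their codes.

\begin{lemma}\label{lem:order-type}
The set $T(\sigma)$ has order type $\omega^{\omega^{\|\sigma\|}}$. The trees with a given number at the root form a subset of smaller order type.
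\end{lemma}
\begin{proof}
We use induction on~$\|\sigma\|$. In the three cases of the definition, the trees with root number~$n$ have order type
\begin{equation*}
1,\qquad\omega^{\omega^{\|\tau\|}\cdot n},\qquad\omega^{\omega^{\xi_n}}\quad\text{with }\xi_n=\|\tau\|+\omega^{\eta[1]}+\dots+\omega^{\eta[n]},
\end{equation*}
respectively. It remains to sum over~$n$, using~(\ref{eq:ladder}) in the last case.
\end{proof}

Call a graph on~$T$ \emph{reduced} if trees with the same root number are never adjacent. The following standard reduction rests on the theorem of Erd\H{o}s and Milner~\cite{erdos-milner}: for countable~$\nu$ and finite~$h$, any graph on $\omega^{1+\nu\cdot h}$ has an independent set of type~$\omega^{1+\nu}$ or a clique of size~$2^h$.

\begin{lemma}\label{lem:reduced}
For any graph on~$\alpha$ without a clique of size five, there is an order embedding of~$T$ into~$\alpha$ that induces a reduced graph on~$T$.
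\end{lemma}
\begin{proof}
From $\nu<\omega^{\omega^\beta}$ we get $\omega^{1+\nu\cdot 3}<\alpha$. Thus each non-empty final segment of~$\alpha$ contains bounded independent sets of all order types below~$\alpha$. By Lemma~\ref{lem:order-type} we can successively map the trees with root number $1,2,\dots$ onto such sets.
\end{proof}

Next, we describe the level of a node by tracing the origin of its top entry. Consider a node~$\mu$ that is neither the root nor a leaf. The top entry of its stack was put there by a unique expanding ancestor~$\nu$, as the $i$-th of the entries $\eta[1],\dots,\eta[n]$. We call $\nu$ the \emph{creator} and $i$ the \emph{index} of~$\mu$.

\begin{definition}
The \emph{lineage} of a node~$\mu$ that is not a leaf consists of~$\mu$, its creator, the creator of the latter, and so on up to the root. We say that $\mu$ lies in \emph{component~$i$} of an expanding node~$\nu$ if its lineage contains a node with creator~$\nu$ and index~$i$.
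\end{definition}

The root lies in every lineage because its stack has a single entry. It is here that we use the indecomposability of the exponent $\gamma=\omega^\beta$. The following is immediate from the way in which stacks are processed:
\begin{equation}\label{eq:branch}
\parbox{0.85\textwidth}{Let $\nu$ be an expanding node with number~$n$. For each $i\leq n$, any branch through~$\nu$ contains exactly one node with creator~$\nu$ and index~$i$. For $i>j$, the nodes of the branch in component~$i$ of~$\nu$ are proper ancestors of those in component~$j$.}
\end{equation}
For distinct leaves $a$ and $b$, let $a\wedge b$ be their last common ancestor. Note that this is a branching node.

\begin{definition}
Consider a tree in~$T$ with a set~$C$ of leaves. The nodes $a\wedge b$ for distinct $a,b\in C$ are called \emph{forks}. A number~$i$ is a \emph{mark} of a branching node if its $i$-th immediate subtree contains a leaf from~$C$. It is a mark of an expanding node if some fork lies in component~$i$ of that node. Leaves have no marks.
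\end{definition}

Each fork has the form $a\wedge b$ for consecutive elements $a,b$ of~$C$. The next result shows that a node which governs all forks can be recognised by counting marks.

\begin{lemma}\label{lem:pivot}
If $C$ has at least two elements, then some node has at least two marks. The first such node, which we call the pivot, lies in the lineage of every fork.
\end{lemma}
\begin{proof}
Let $\mu$ be the last common ancestor of all leaves in~$C$. It is a fork, and all other forks are descendants of~$\mu$. Among the nodes that lie in the lineage of every fork, let $\nu$ be the one closest to~$\mu$. If we have $\nu=\mu$, then $\nu$ has at least two marks. Otherwise $\nu$ is an expanding node. If it had a single mark~$i$, then~(\ref{eq:branch}) would show that the node with creator~$\nu$ and index~$i$ in the lineage of~$\mu$ lies in the lineage of every fork. This contradicts the choice of~$\nu$.

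Any earlier node~$\nu'$ with a mark is an ancestor of a leaf in~$C$, and hence a proper ancestor of~$\nu$. If $\nu'$ is branching, its only mark points towards~$\nu$. If it is expanding, then a fork in one of its components has both $\nu'$ and~$\nu$ in its lineage. So the only mark of~$\nu'$ is the component that contains~$\nu$.
\end{proof}

If the pivot is a branching node, it is thus the only fork. If it is expanding, the forks are distributed over at least two of its components. We now describe how two trees are written down together.

\begin{definition}
A \emph{transcript} is a finite sequence of entries $(s,M,n)$, where $s\in\{0,1\}$ is called the side, $n$ is a number and $M\subseteq\{1,\dots,n-1\}$. We require that
\begin{enumerate}[label=(\alph*)]
\item the first entry, if there is one, has side~$0$,
\item the numbers in $M\cup\{n\}$ exceed those in all earlier entries,
\item for each side, the last components~$n$ of its entries form an initial segment of the code of a tree in~$T$.
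\end{enumerate}
The transcript is \emph{complete} if both codes are complete. In this case, its entries correspond to the nodes of two trees. A \emph{cut} of either tree is a node, other than the root, whose entry directly follows an entry of the other side. A complete transcript is \emph{proper} if all cuts are leaves and each~$M$ is the set of marks of the corresponding node, with respect to the set of cuts of its tree.
\end{definition}

In a proper transcript we write $a_1<a_2<\dots$ for the cuts of side~$0$ and $b_1<b_2<\dots$ for those of side~$1$. Negative subscripts count from the end, so that $a_{-1}$ is the last cut of side~$0$. A tree \emph{reaches} a leaf when all earlier nodes have been entered. The cuts divide each tree into \emph{phases}, and the phases alternate: side~$0$ runs until it reaches~$a_1$, then side~$1$ until it reaches~$b_1$, then side~$0$ until it reaches~$a_2$, and so on. There are two possibilities. In a \emph{staggered} transcript, both sides have the same number of cuts and side~$0$ ends first. In a \emph{nested} transcript, side~$0$ has one additional cut and ends last.

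From now on we fix a reduced graph on~$T$ and a non-principal ultrafilter~$\U$ on the set of numbers. A property holds for \emph{almost all} tuples $m_1<\dots<m_k$ if it holds for $\U$-almost all~$m_1$, for $\U$-almost all~$m_2$, and so on. This defines an ultrafilter on $k$-tuples. Its projection to any $l$ coordinates is the corresponding ultrafilter on $l$-tuples. For fixed $s$ and~$r$, we identify entries $(s,M,n)$ with $|M|=r$ and increasing tuples of length $r+1$. As there is no infinite chain of transcripts, we can make the following recursive definition.

\begin{definition}
A complete transcript is \emph{winning} if it is proper and its two trees are adjacent. An incomplete transcript~$t$ is winning if there are a side~$s$ and an integer $r\geq0$ such that almost all entries $(s,M,n)$ with $|M|=r$ extend~$t$ to a winning transcript. All other transcripts are \emph{losing}.
\end{definition}

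\section{From losing transcripts to independent sets}\label{sect:independent}

In this section we assume that the empty transcript is losing, and we construct an independent set of order type~$\alpha$. We first replace the ultrafilter by a single set.

\begin{lemma}\label{lem:H}
There is an infinite set $H=\{h_0<h_1<\dots\}$ with the following property. A transcript is losing if each of its entries $(s,M,n)$ satisfies
\begin{equation*}
M\cup\{n\}\subseteq\{h_k\,|\,k\geq|M|\}.
\end{equation*}
\end{lemma}
\begin{proof}
Consider a losing transcript~$t$, a side~$s$ on which it can be extended, and an integer $r\geq 0$. Call a tuple of length at most $r+1$ good for $(t,s,r)$ if almost all its extensions to length $r+1$ yield a losing extension of~$t$ on side~$s$. The empty tuple is good, and a good tuple of length at most~$r$ stays good when we append $\U$-almost any number. Choose $h_k$ so that appending it preserves goodness whenever we have $r\leq k$ and both $t$ and the tuple use only numbers from $\{h_0,\dots,h_{k-1}\}$. These are finitely many conditions. The claim follows by induction on the length of the transcript.
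\end{proof}

We now build a set $X\subseteq T$. Each node that we create receives a block $A\cup\{n\}\subseteq H$ with $A\subseteq\{1,\dots,n-1\}$, where $n$ is the number of the node. The block lies above~$h_{|A|}$ and above all blocks that were used before. Entries of stacks are classified as \emph{open} or \emph{closed}, and certain nodes are \emph{active}:
\begin{itemize}[label={--}]
\item The entry~$\beta$ at the root is open. The $i$-th new entry $\eta[i]$ at an expanding node is open if the replaced entry~$\eta$ was open and we have $i\in A$. Otherwise it is closed. The remaining entries keep their status.
\item The root is active, and so is the child of an active expanding node. The $i$-th child of an active branching node is active when we have $i\in A$.
\end{itemize}
The trees are built in segments, which start at certain partial trees called \emph{positions}. The empty partial tree is a position. For each position~$u$ and each $K\geq 2$ we form one extension~$u_K$, as follows. We add the next node and keep adding nodes until the tree is complete or reaches an active leaf. In the latter case, $u_K$ is a new position. Within this segment we take $|A|=K$ at nodes with open top entry, $|A|=1$ at nodes with closed top entry, and $A=\emptyset$ at leaves. The countably many segments are built one after the other in $\omega$ steps, with $u_K$ before~$u_{K+1}$. Let $X$ be the set of complete trees that arise.

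\begin{lemma}\label{lem:independent}
The set $X$ is independent.
\end{lemma}
\begin{proof}
Since our graph is reduced, it suffices to consider $x,y\in X$ with different root numbers. These trees have no common segment. List the nodes of both in the order of their numbers, with side~$0$ for the tree that starts. A segment is never interrupted in this list, so that all cuts are active leaves.

We claim that the marks of each node lie in its set~$A$. For branching nodes this holds because the cuts are active. In particular, any fork has $|A|\geq 2$ and hence an open top entry. It follows that all nodes in its lineage have open top entries, and that the index of each (apart from the root) lies in the set~$A$ of its creator. This proves the claim for expanding nodes. By adding the marks to our list we thus obtain a proper transcript. It is losing by Lemma~\ref{lem:H}, so that $x$ and $y$ are not adjacent.
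\end{proof}

\begin{proposition}\label{prop:losing}
If the empty transcript is losing, then $T$ has an independent subset of order type~$\alpha$.
\end{proposition}
\begin{proof}
It remains to prove $\otp(X)\geq\alpha$. The open entries in the stack of a node form its \emph{open stack}~$\sigma$, and we call $\omega^{\|\sigma\|}$ the weight of the node. Given a position~$u$, consider the active nodes that have not been entered but are known to exist, because they are the root or their parent has been entered. Omit the leaf at which $u$ stops, and call the others \emph{pending}. If $\nu_1,\dots,\nu_k$ are the pending nodes in preorder and $w_1,\dots,w_k$ are their weights, we put
\begin{equation*}
\rho(u):=w_k+\dots+w_1.
\end{equation*}
Let $X_u$ consist of the trees in~$X$ that extend~$u$. We show $\otp(X_u)\geq\omega^{\rho(u)}$ by induction over the well-founded tree of positions. For the empty position, this is the desired inequality.

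For $k=0$ we only need $X_u\neq\emptyset$, which is clear. For $k>0$ each $u_K$ is a position, and $X_u$ is the ordered sum of the sets~$X_{u_K}$. So it suffices to establish
\begin{equation}\label{eq:sum}
\textstyle\sum_{K\geq2}\omega^{\rho(u_K)}\geq\omega^{\rho(u)}.
\end{equation}
The segment from $u$ to~$u_K$ stops at the first active leaf in the subtree with root~$\nu_1$. If the open stack of~$\nu_1$ is empty, then no new pending nodes arise. We get $\rho(u)=\rho(u_K)+1$ for all~$K$, which yields~(\ref{eq:sum}).

Now assume that $\nu_1$ has open stack $(\eta,\tau)$. When the segment arrives at the entry~$\eta$ on its way to the first active leaf, there are two cases. For $\eta=0$ it leaves $K-1$ pending nodes with open stack~$\tau$. For $\eta>0$ the open stack becomes
\begin{equation*}
(\eta[i_K],\dots,\eta[i_1],\tau)\quad\text{with }i_1<\dots<i_K.
\end{equation*}
By induction on~$\eta$ we see that the segment always leaves a pending node whose open stack ends with~$\tau$. For $\eta>0$ we apply this fact to the displayed stack. In view of $i_j\geq j$, we obtain a new pending node of weight at least $\omega^{\xi_K}$ with
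\begin{equation*}
\xi_K=\|\tau\|+\omega^{\eta[1]}+\dots+\omega^{\eta[K-1]}.
\end{equation*}
In both cases, the contributions of the new pending nodes have supremum at least $\omega^{\|\tau\|+\omega^\eta}=w_1$. As $\nu_2,\dots,\nu_k$ remain pending, we get $\sup_K\rho(u_K)\geq\rho(u)$, and~(\ref{eq:sum}) follows.
\end{proof}

\section{From winning transcripts to cliques}\label{sect:cliques}

In this section we assume that the empty transcript is winning, and we construct pairwise adjacent trees $x_1,\dots,x_5$. Theorem~\ref{thm:main} will be deduced at the end.

For each incomplete winning transcript, we fix a pair $(s,r)$ that witnesses that it is winning. We call this assignment the \emph{strategy}. A \emph{completion} of a winning transcript~$t$ is a complete extension that is reached through winning transcripts, with the side and the size of~$M$ in each new entry as prescribed by the strategy.

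Let $f$ be a function with finitely many values, defined on the completions of~$t$. We extend $f$ to $t$ and the intermediate transcripts by recursion: its value is the one that it takes after almost all entries of the prescribed form. We think of $f$ as a \emph{question} and of $f(t)$ as the \emph{predicted answer}. Once a question has been asked, we only use entries that keep the transcript winning and preserve the predicted answer. At any time we will have asked finitely many questions, so that almost all entries remain acceptable. A completion is \emph{admissible} if it gives the predicted answers to all questions asked so far. Admissible completions exist, since we can continue with acceptable entries.

For $1\leq u<v\leq5$ we build a transcript, called \emph{play~$uv$}, with $x_u$ on side~$0$ and $x_v$ on side~$1$. We may enter the next node of~$x_u$ when the strategy calls for~$x_u$ in all four of its plays. It then prescribes the sizes of four sets $M_1,\dots,M_4$, one for each play. We are free to decide how the elements of these sets are interleaved and which of them coincide. Indeed, any such pattern determines the length of a tuple that enumerates $M_1\cup\dots\cup M_4\cup\{n\}$. For almost all tuples of this length, each of the four projections $(M_j,n)$ is acceptable. We use this freedom to make cuts from different plays coincide.

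\begin{definition}
A \emph{designated cut} of~$x_u$ in a play is a rule that selects a cut of~$x_u$ in each admissible completion of the play. A \emph{link} between two plays of~$x_u$ is a requirement of the form $c=c'$ or $(c,d)=(c',d')$, where $c<d$ are designated cuts in the first play and $c'<d'$ are designated cuts in the second.
\end{definition}

\begin{lemma}\label{lem:links}
Assume that the links for~$x_u$ are the edges of a forest on its four plays. Whenever a node of~$x_u$ is to be entered, we can do so in a way that preserves the following. Given a link and a node~$\mu$ of~$x_u$ that has been entered or comes next, each of the statements
\begin{enumerate}[label=(\alph*)]
\item $\mu$ lies on the branch to~$c$,
\item $\mu$ lies on the branch to~$d$,
\item $\mu$ lies in the lineage of $c\wedge d$
\end{enumerate}
has the same truth value in all admissible completions of the first play. This is also its truth value, with $c',d'$ in place of $c,d$, in all admissible completions of the second. For a link $c=c'$ we only consider~(a).
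\end{lemma}

In particular, $x_u$ reaches $c$ precisely when it reaches~$c'$, and likewise for $d$ and~$d'$.

\begin{proof}
All three statements are true at the root. Assume that we are about to enter~$\mu$, and consider one link.

Let $\mu$ be a branching node. For each designated cut whose branch passes through~$\mu$, we ask which of the $r$ marks of~$\mu$ points to it: the first, the second, and so on. Here $r$ is given by the strategy, so that there are finitely many possible answers. If both branches pass through~$\mu$, the two answers differ precisely when we have $\mu=c\wedge d$. For a branching node this is equivalent to~(c). So the answers differ in the first play precisely when they differ in the second, and then they are in increasing order in both. We can thus require that the corresponding marks of the two plays coincide.

If $\mu$ is an expanding node that satisfies~(c), we ask which of its marks is the component that contains $c\wedge d$, respectively $c'\wedge d'$. We require that these two marks coincide. In all other cases we require nothing.

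Each link has now given an order preserving identification between some marks of one play and some marks of another. As the links form a forest, we can amalgamate the four finite linear orders one at a time. We enter~$\mu$ according to the resulting pattern.

Let $\mu'$ be the next node. Statements~(a) and~(b) for~$\mu'$ are determined by the same statements for its parent and, if the parent is branching, by the marks that were identified there. By~(\ref{eq:branch}), statement~(c) holds for~$\mu'$ precisely when $\mu'$ satisfies~(a) and~(b), its creator satisfies~(c), and its index is the mark that was identified at the creator. All these data agree in the two plays.
\end{proof}

At the start of each play, we ask whether it will be staggered or nested, and whether side~$1$ will have $0$, $1$, $2$ or more cuts. The predicted answers are the same in all ten plays.

In the nested case with at least two cuts on side~$1$, we need more information. Side~$0$ then has at least three cuts, and we consider its pivot. Call the transcript \emph{flat} if the pivot is a branching node, and put $i:=1$ in this case. Call it \emph{descending} if the pivot is expanding and, for some~$i$, the fork $a_i\wedge a_{i+1}$ lies in a larger component of the pivot than $a_{i+1}\wedge a_{i+2}$. In this case we take the least such~$i$. In the remaining case we call the transcript \emph{ascending}. By Lemma~\ref{lem:pivot}, an ascending transcript becomes descending when the cuts are enumerated from right to left, and we define~$i$ with respect to this enumeration. At the start of play~$23$ we ask which of the three cases will occur, and whether $a_{i+2}$ will be the last cut in the relevant enumeration. From now on $i$ refers to play~$23$, and superscripts indicate the play to which a cut belongs. The value of~$i$ need not be predictable, but $a_i^{23}$, for example, is a designated cut.

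\begin{lemma}\label{lem:compress}
In the flat and descending cases, assume that the forest of links for~$x_2$ includes
\begin{equation*}
(a_{-2},a_{-1})^{24}=(a_{i+1},a_{i+2})^{23}.
\end{equation*}
Then the construction from Lemma~\ref{lem:links} can be carried out so that $a_i^{23}$ precedes all cuts of~$x_2$ in play~$24$. In the ascending case the same holds with left and right exchanged.
\end{lemma}
\begin{proof}
As long as the nodes of~$x_2$ have at most one mark, we give them the same marks in plays~$23$ and~$24$. This is possible because the two transcripts are equal up to this point, so that the strategy prescribes the same number of marks. It is clearly compatible with the link. By Lemma~\ref{lem:pivot} we arrive at a node~$\nu$ that is the pivot in both plays, before any cut is reached.

In the flat case, $\nu$ is the only fork in either play, so that the cuts correspond to its marks. The link identifies the last two marks of play~$24$ with the second and third mark of play~$23$. We place all other marks of play~$24$ between the first and second mark of play~$23$. This gives the claim.

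In the other cases $\nu$ is expanding. The link identifies a mark of play~$24$ with the mark~$m$ of play~$23$ that is the component of $a_{i+1}^{23}\wedge a_{i+2}^{23}$. The fork $\mu:=a_i^{23}\wedge a_{i+1}^{23}$ lies in a component $m'>m$. We choose the pattern at~$\nu$ so that all marks of play~$24$ are smaller than the mark that follows~$m$ in play~$23$. In particular they are smaller than~$m'$.

Write $c$ for the shared cut~$a_{i+1}^{23}$, and let $\ell\neq c$ be a cut of~$x_2$ in play~$24$. By Lemma~\ref{lem:pivot}, the fork $\ell\wedge c$ lies in a component of~$\nu$ that is marked in play~$24$. Both $\mu$ and $\ell\wedge c$ lie on the branch to~$c$. Hence~(\ref{eq:branch}) shows that $\ell\wedge c$ is a proper descendant of~$\mu$. So $\ell$ lies in the same immediate subtree of~$\mu$ as~$c$. This subtree is to the right of~$a_i^{23}$ in the descending case, and to its left in the ascending case.

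The comparison is also valid while $x_2$ is incomplete. As soon as $\ell$ or $a_i^{23}$ is reached, one of the nodes $\ell\wedge c$ and $\mu$ has been entered. By Lemma~\ref{lem:links} it lies on the branch to~$c$ in both plays, and the argument applies in any admissible completion of the other play.
\end{proof}

It remains to avoid a deadlock, in which no tree is called for in all four of its plays. Suppose that we have chosen links and, possibly, the inequality from Lemma~\ref{lem:compress}. Take an admissible completion of each play separately. This fixes the numbers of cuts and the value of~$i$. Assume that our requirements, together with the order of the cuts within each play, determine a linear arrangement of all cuts of~$x_u$, for each~$u$. This arrangement divides $x_u$ formally into \emph{pieces}, and each phase of a play is a union of pieces. A \emph{timetable} is a linear order on the pieces of all five trees that respects their order within each tree and the order of the phases within each play.

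\begin{lemma}\label{lem:timetable}
Assume that the links for each tree form a forest, and that we obtain linear arrangements and a timetable for any choice of admissible completions. Then there is a clique of size five.
\end{lemma}
\begin{proof}
We enter nodes as in Lemmas~\ref{lem:links} and~\ref{lem:compress}. Consider a moment at which some tree is incomplete, and choose admissible completions and a timetable. By the two lemmas, the cuts that have been reached in each tree form an initial segment of its linear arrangement. Take the first unfinished piece in the timetable, say in~$x_u$. In any play of~$x_u$, the phase that contains this piece is unfinished, while all earlier phases are finished. So the strategy calls for~$x_u$ in all four plays, and we can continue. After finitely many steps all trees are complete. The ten transcripts are then complete and winning, so that the trees are pairwise adjacent.
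\end{proof}

\begin{proposition}\label{prop:winning}
If the empty transcript is winning, then there is a clique of size five.
\end{proposition}
\begin{proof}
We give links and a timetable for each outcome of the initial questions.

\emph{Case 1: side~$0$ has at most two cuts.} Here we write a timetable as the list of trees to which the successive pieces belong. In the staggered case with $q\leq2$ cuts on each side, we link the cuts of each tree so that they are the same in all four plays. The timetable consists of $q+1$ repetitions of $12345$. In the nested case, we make the cuts of each tree the same in all plays where it is on side~$0$. If side~$1$ has no cut, the timetable is $123454321$. If side~$1$ has one cut, we make it the same in all plays where the tree is on side~$1$. For $x_2,x_3,x_4$ we also link it to their cut~$a_2$. The timetable is then $12345\,4321\,54321$. In each case the required identifications are generated by a forest of links.

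\emph{Case 2: the plays are staggered, with at least three cuts on each side.} We use the following links:
\begin{align*}
x_1:\quad&(a_1,a_{-1})^{13}=(a_{-2},a_{-1})^{12},\quad a_{-1}^{13}=a_1^{14},\quad a_{-1}^{14}=a_1^{15},\\
x_2:\quad&(a_1,a_{-1})^{23}=(b_{-2},b_{-1})^{12},\quad a_{-1}^{23}=a_1^{24},\quad(a_1,a_{-1})^{24}=(a_1,a_2)^{25},\\
x_3:\quad&(b_1,b_{-1})^{23}=(b_{-2},b_{-1})^{13},\quad b_{-1}^{23}=a_1^{34},\quad(a_1,a_{-1})^{34}=(a_1,a_2)^{35},\\
x_4: \quad&b_{-1}^{14}=b_1^{24},\quad(b_1,b_{-1})^{24}=(a_1,a_2)^{45},\quad(b_1,b_{-1})^{34}=(a_2,a_3)^{45},\\
x_5:\quad&b_{-1}^{15}=b_1^{25},\quad(b_1,b_{-1})^{25}=(b_1,b_2)^{45},\quad(b_1,b_{-1})^{35}=(b_2,b_3)^{45}.
\end{align*}
Each link puts all cuts of one play between two consecutive cuts of another, or after its last cut, with the endpoints shared. One reads off that the links form forests and determine linear arrangements.

The timetable consists of stages, which are the rows of the following table. During stage~$uv$ only $x_u$ and $x_v$ move. They alternate as in play~$uv$, until they have reached the points in the third column. The other two columns list the cuts of play~$uv$ that are reached in other stages, with that stage in brackets.
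\begin{equation*}
\small
\begin{array}{c|l|l|l}
\text{stage}&\text{reached earlier}&\text{stage stops at}&\text{reached later}\\\hline
12&&a_{-2},\ b_{-2}&a_{-1}\,[13],\ b_{-1}\,[23]\\
13&a_1\,[12]&b_{-2},\ a_{-1}&b_{-1}\,[23]\\
23&a_1\,[12],\ b_1\,[13]&a_{-1},\ b_{-1}&\\
14&a_1\,[13]&a_{-1},\ b_{-1}&\\
15&a_1\,[14]&b_{-1},\ \text{end of }x_1&\\
24&a_1\,[23],\ b_1\,[14]&a_{-1},\ b_{-1}&\\
25&a_1\,[23],\ b_1\,[15],\ a_2\,[24]&b_{-1},\ \text{end of }x_2&\\
34&a_1\,[23],\ b_1\,[24]&a_{-1},\ b_{-1}&\\
35&a_1\,[23],\ b_1\,[25],\ a_2\,[34]&b_{-1},\ \text{end of }x_3&\\
45&a_1\,[14],\ b_1\,[15],\ a_2\,[24],&\text{ends of }x_4,x_5&\\
&b_2\,[25],\ a_3\,[34],\ b_3\,[35]&&
\end{array}
\end{equation*}
By the links, no cut of another play lies strictly between the points at which a tree starts and stops in a given stage. The rows show that the cuts of each play are reached in the order $a_1,b_1,a_2,b_2,\dots$. Also, a tree that has reached one of these cuts takes part in no other stage until its partner has finished the next phase, and the trees start and end in the order $x_1,\dots,x_5$. So we do have a timetable.

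\emph{Case 3: the plays are nested with at least two cuts on side~$1$, and play~$23$ is flat or descending.} We use the inequality $a_i^{23}<a_1^{24}$ from Lemma~\ref{lem:compress} and the links
\begin{align*}
x_1:\quad&(a_1,a_{-1})^{15}=(a_1,a_2)^{14},\qquad(a_1,a_{-1})^{14}=(a_1,a_2)^{13},\\
&(a_1,a_{-1})^{13}=(a_1,a_2)^{12},\\
x_2:\quad&(a_1,a_{-1})^{25}=(a_{-2},a_{-1})^{24},\qquad(a_{-2},a_{-1})^{24}=(a_{i+1},a_{i+2})^{23},\\
&(a_{i+2},a_{-1})^{23}=(b_1,b_2)^{12},\tag{$*$}\\
x_3:\quad&(a_1,a_{-1})^{35}=(a_{-2},a_{-1})^{34},\qquad(a_1,a_{-1})^{34}=(b_i,b_{i+1})^{23},\\
&(b_1,b_{-1})^{13}=(b_{i+1},b_{i+2})^{23},\tag{$**$}\\
x_4:\quad&(a_1,a_{-1})^{45}=(b_{-2},b_{-1})^{34},\qquad(b_1,b_{-1})^{34}=(b_{-2},b_{-1})^{24},\\
&b_{-1}^{24}=b_1^{14},\\
x_5:\quad&b_{-1}^{45}=b_1^{35},\qquad b_{-1}^{35}=b_1^{25},\qquad b_{-1}^{25}=b_1^{15}.
\end{align*}
If $a_{i+2}^{23}$ is predicted to be the last cut of its side, then so is~$b_{i+1}^{23}$. In this situation we replace $(*)$ by $a_{i+2}^{23}=b_1^{12}$ and $(**)$ by $b_1^{13}=b_{i+1}^{23}$.

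Again the links form forests. They determine linear arrangements, except for the position of the cuts of~$x_2$ that precede $a_{-2}^{24}$ in play~$24$. The inequality puts these between $a_i^{23}$ and~$a_{i+1}^{23}$. The timetable begins with a stage~$0$, in which $x_1$ runs to its first cut. It continues as follows, where play~$23$ has a second stage~$23'$.
\begin{equation*}
\small
\begin{array}{c|l|l|l}
\text{stage}&\text{reached earlier}&\text{stage stops at}&\text{reached later}\\\hline
23&&a_i,\ b_i&a_{i+1}\,[24],\ b_{i+1}\,[35],\\
&&&a_{i+2}\,[25],\ b_{i+2}\,[13]\\
24&&b_{-2},\ a_{-2}&b_{-1}\,[45],\ a_{-1}\,[25]\\
34&a_1\,[23],\ b_1\,[24]&b_{-2},\ a_{-2}&b_{-1}\,[45],\ a_{-1}\,[35]\\
45&a_1\,[34]&b_{-1},\ a_{-1}&\\
35&a_1\,[34],\ b_1\,[45]&b_{-1},\ a_{-1}&\\
25&a_1\,[24],\ b_1\,[35]&b_{-1},\ a_{-1}&\\
15&a_1\,[0],\ b_1\,[25]&a_{-1},\ \text{end of }x_5&\\
14&a_1\,[0],\ b_1\,[45],\ a_2\,[15]&a_{-1},\ \text{end of }x_4&\\
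13&a_1\,[0],\ b_1\,[35],\ a_2\,[14]&b_{-1},\ a_{-1}&\\
23'&\text{see the first row}&a_{-1},\ \text{end of }x_3&\\
12&a_1\,[0],\ b_1\,[25],&\text{ends of }x_2,x_1&\\
&a_2\,[13],\ b_2\,[23']&&
\end{array}
\end{equation*}
If $a_{i+2}^{23}$ is the last cut of its side, the entries $b_{i+2}\,[13]$ and $b_2\,[23']$ are omitted, and only $x_3$ moves in stage~$23'$. Similarly, only $x_3$ moves in stage~$34$ if we have $b_1^{34}=b_{-2}^{34}$. The conditions for a timetable are read off as in Case~2. The trees now start in the order $x_1,\dots,x_5$ and end in the opposite order, as nested plays require.

\emph{Case 4: as Case~3, but play~$23$ is ascending.} We enumerate the cuts in all plays from right to left and use the links from Case~3, together with the last assertion of Lemma~\ref{lem:compress}. The sequence of sides of the phases in a nested transcript reads the same in both directions. Hence the reverse of the order from Case~3 is a timetable.

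In all four cases we can conclude by Lemma~\ref{lem:timetable}.
\end{proof}

We now have all ingredients for the classification that was stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume~(i). If $\alpha$ was the sum of two smaller ordinals, the complete bipartite graph between the two summands would contradict~(i). So we have $\alpha\in\{\omega,\omega^2\}$ or $\alpha>\omega^2$. In the latter case, the theorem of Galvin and Larson yields $\alpha=\omega^{\omega^\gamma}$ with $\gamma>0$. By~(\ref{eq:negative}), the Cantor normal form of~$\gamma$ has a single term~$\omega^\beta$. This gives~(ii).

Conversely, statement~(i) holds for $\omega$ and~$\omega^2$ by the theorems of Ramsey and Specker. Consider a graph on $\alpha=\omega^{\omega^{\omega^\beta}}$ that has no clique of size five. By Lemma~\ref{lem:reduced} it induces a reduced graph on~$T$, which has no such clique either. Due to Proposition~\ref{prop:winning}, the empty transcript must be losing. Proposition~\ref{prop:losing} then provides an independent subset of~$T$ with order type~$\alpha$. Its image under the embedding is independent in the given graph and has the same order type.
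\end{proof}

\end{document}
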